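\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand\P{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\Z{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\newcommand\df{\operatorname{def}}
\newcommand\CT{{\mathcal T}}
\newcommand\CU{{\mathcal U}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The Ryser--Brualdi--Stein problem for sparse random sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Montgomery, every Latin square of large order $N$ has a partial transversal with $N-1$ cells. In this paper, we determine, up to a power of $\log N$, how far this property is inherited by random sets of rows, columns and symbols.

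Take an arbitrary Latin square of order $N$, and choose $m$ rows, $m$ columns and $m$ symbols at random. We show that if $m\ge \sqrt N(\log N)^C$, then with high probability they carry a partial transversal with $m-1$ cells. The number $m-1$ cannot be improved in general. For every Latin square, the conclusion fails if $m\to\infty$ and $m\le(1-\eps)\sqrt{(N\log N)/2}$. The theorem is stable under small adversarial changes of the three sets.

Our main tool is a spread distribution on large Latin trades, obtained by labelling a random cubic graph. As an application, we show that in every Latin square the smallest absorbing partial transversal has $N^{1/2+o(1)}$ cells.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Transversals in Latin squares}
A \emph{Latin square} of order $N$ is an $N\times N$ array of $N$ symbols in which each symbol occurs once in each row and once in each column. A \emph{partial transversal} is a set of cells no two of which share a row, a column or a symbol.

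The Ryser--Brualdi--Stein conjecture \cite{Ryser,BR,Stein} predicts that there is always a partial transversal with $N-1$ cells, and one with $N$ cells if $N$ is odd. Brouwer--de Vries--Wieringa \cite{BVW} and Woolbright \cite{Wool} found $N-\sqrt N$ cells. Hatami--Shor \cite{HS} reduced the loss to $O(\log^2N)$, and Keevash--Pokrovskiy--Sudakov--Yepremyan \cite{KPSY} reduced it to $O(\log N/\log\log N)$. The first half of the conjecture was then proved for large squares by Montgomery \cite{Mont}; the survey \cite{MontSurvey} gives a full account.

\begin{theorem}[Montgomery]\label{thm:Mont}
Every Latin square of sufficiently large order $N$ has a partial transversal with $N-1$ cells.
\end{theorem}

We identify a Latin square with a $3$-partite hypergraph $H$. Its parts $V_1,V_2,V_3$ are the rows, the columns and the symbols, and its hyperedges are the $N^2$ \emph{cells}. Two vertices from different parts lie in exactly one cell. Partial transversals are the \emph{matchings} of $H$, and $V(M)$ denotes the set of vertices covered by a matching $M$.

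\begin{definition}
A set $W$ of vertices is \emph{$k$-balanced} if it has $k$ vertices in each part, and \emph{balanced} if this holds for some $k$. Its \emph{defect} $\df(W)$ is $k$ minus the largest size of a matching $M$ with $V(M)\subset W$.
\end{definition}

\noindent{\it Notation.} The order $N$ is always assumed to be large. Constants hidden in $O(\cdot)$ are absolute unless a subscript says otherwise, and all estimates are uniform in the Latin square. A \emph{$p$-random} subset contains each element independently with probability $p$. Logarithms are natural unless a base is shown. The words \emph{node} and \emph{edge} are reserved for auxiliary graphs. Such a graph $\Gamma$ has $v(\Gamma)$ nodes and $e(\Gamma)$ edges.

\subsection{New setting: random rows, columns and symbols}
Let $W_m$ be a uniformly random $m$-balanced set. Theorem \ref{thm:Mont} says that $\df(W_N)\le1$. We study the following question.

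\begin{problem}\label{problem}
How large must $m$ be to ensure that, for every Latin square of order $N$, we have $\df(W_m)\le 1$ with high probability?
\end{problem}

There are two evident obstructions.

\begin{example}\label{ex:sum}
Take the addition table of $\Z/N\Z$. If $W_m=X\cup Y\cup Z$ has defect zero, then $\sum X+\sum Y=\sum Z$. Exposing one element of $Z$ last, we see that this has probability at most $1/(N-m+1)$. So defect one is the right target.
\end{example}

\begin{example}
In any Latin square, a vertex of $W_m$ lies on average in $m^2/N$ cells inside $W_m$. If $m$ is much smaller than $\sqrt N$, then most vertices lie in none.
\end{example}

Problem \ref{problem} resembles Shamir's problem on perfect matchings in random hypergraphs, which was solved by Johansson--Kahn--Vu \cite{JKV}. Here, however, only the vertices are random, and the cells are fixed by an adversary.

\subsubsection{Earlier results}
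The closest work concerns multiplication tables of groups. M\"uyesser and Pokrovskiy \cite[Theorem 1.1]{MP} proved the following random version of the Hall--Paige conjecture.

\begin{theorem}[M\"uyesser--Pokrovskiy]\label{thm:MP}
Let $H$ be the table of a group $G$ of order $N$, and let $R$ be a $p$-random set of vertices, where $p\ge N^{-1/10^{105}}$. With high probability, every balanced set $W=X\cup Y\cup Z$ with
\[
|W\triangle R|\le (p/\log N)^{10^{30}}N\quad\text{and}\quad \sum X+\sum Y=\sum Z\ \text{ in } G^{\rm ab}
\]
has defect zero.
\end{theorem}

For arbitrary Latin squares, the results of \cite{KPSY,Mont} concern dense structures. At a sparse value such as $m=N^{0.9}$, the only general estimates we know of come from the R\"odl nibble (see Theorem \ref{thm:MR} below). They bound the defect by $m(m^2/N)^{-\alpha}$ for a constant $\alpha>0$, and so leave polynomially many vertices uncovered.

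\section{New results for random sets}

Our contributions are the following.

\begin{itemize}
\item Theorem \ref{thm:main} and Proposition \ref{prop:lower} solve Problem \ref{problem} up to a power of $\log N$. The threshold is $N^{1/2+o(1)}$ for every Latin square.

\vskip2mm

\item Theorem \ref{thm:robust} allows an adversary to modify the random set after seeing it.

\vskip2mm

\item Theorem \ref{thm:trade} provides, in an arbitrary Latin square, a spread family of large trades. These take the place of the small gadgets from which absorbers are usually built.
\end{itemize}

\subsection{The threshold}

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $C$ such that, for every Latin square of order $N$ and every $m$ with $\sqrt N(\log N)^C\le m\le N$,
\[
\P\big(\df(W_m)\le 1\big)=1-O(N^{-2}).
\]
\end{theorem}

We do not use Theorem \ref{thm:Mont}, so the case $m=N$ gives another proof of it. The next statement shows that no Latin square has a substantially smaller threshold.

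\begin{proposition}[Sharpness]\label{prop:lower}
Fix $0<\eps<1$. If $m\to\infty$ and $m\le(1-\eps)\sqrt{(N\log N)/2}$, then $\P(\df(W_m)\le1)\to0$, uniformly over Latin squares of order $N$.
\end{proposition}

\subsection{A robust version}
We deduce Theorem \ref{thm:main} from a statement in the style of Theorem \ref{thm:MP}.

\begin{theorem}[Perturbed random sets]\label{thm:robust}
There is an absolute constant $C$ with the following property. Take any Latin square of order $N$, and let $R$ be a $p$-random set of vertices, where $(\log N)^C/\sqrt N\le p\le1$. With probability $1-O(N^{-2})$, every balanced set $W$ with
\begin{equation}\label{eqn:perturb}
|R\setminus W|\le \frac{p\sqrt N}{(\log N)^C},\qquad |W\setminus R|\le\frac{pN}{(\log N)^C}
\end{equation}
has defect at most one.
\end{theorem}

Compared with Theorem \ref{thm:MP}, no group structure is needed, and the exponent $10^{-105}$ becomes the optimal $1/2$. On the other hand, Theorem \ref{thm:MP} allows more deletions in its range and decides when the defect is zero, so it is not a special case of our result.

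\subsection{Spread trades}
Two matchings on the same vertices form a \emph{Latin trade}; see \cite{Cav}. Near the threshold, a random set contains almost no trades of bounded size (Remark \ref{rmk:small}). We work instead with trades of size about $\sqrt N$, in which the second matching takes in a prescribed set $L$ and gives up three vertices.

\begin{theorem}[Spread trades]\label{thm:trade}
There are absolute constants $0<c<1<C_0$ with the following property. Let $L$ be a $k$-balanced set in a Latin square of order $N$, where $1\le k\le c\sqrt N$. Then there is a random matching $T$ with $\lfloor\sqrt N/10\rfloor$ cells such that
\begin{itemize}
\item[\rm(i)] $V(T)\cap L=\emptyset$ and $\df(V(T)\cup L)\le1$ always hold;
\item[\rm(ii)] for every set $S$ of more than $k/4$ cells,
\[
\P(S\subset T)\le\big((\log N)^{C_0}N^{-3/2}\big)^{|S|}.
\]
\end{itemize}
\end{theorem}

We use this result within the absorption method of R\"odl--Ruci\'nski--Szemer\'edi \cite{RRS}. The leftover is shrunk in several rounds, as in iterative absorption \cite{KKO}. The theory of spread measures \cite{ALWZ,FKNP,PP} enters twice: on cells, to find a trade inside a random matching, and on vertices, to find that matching inside $R$. Spreadness and absorption have been combined before for edge-random hypergraphs, for instance by Sah--Sawhney--Simkin \cite{SSS} and Delcourt--Kelly--Postle \cite{DKP}.

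\section{Applications}

\subsection{Small absorbing transversals}
Call a matching $A$ \emph{absorbing} if $\df(V(A)\cup L)\le1$ for every $k$-balanced set $L$ disjoint from $V(A)$ with $k\le\sqrt N$.

\begin{corollary}\label{cor:absorbing}
In every Latin square of large order $N$, the least size of an absorbing matching lies between $\sqrt N-3$ and $\sqrt N(\log N)^{O(1)}$.
\end{corollary}

The proof is at the end of Section \ref{sect:main}.

\subsection{Random orderings}
A union bound over $m$ in Theorem \ref{thm:main} gives the following.

\begin{corollary}
Order the rows, the columns and the symbols of a Latin square independently and uniformly at random. With probability $1-O(1/N)$, simultaneously for all $m$ with $\sqrt N(\log N)^C\le m\le N$, the first $m$ rows, columns and symbols carry a partial transversal with $m-1$ cells.
\end{corollary}

\section{Some lemmas}

\subsection{Spread measures}
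We need a form of the spread lemma that allows $j$ missing elements. It follows from the argument of Park and Pham \cite{PP}, which we reproduce in Appendix \ref{app}.

\begin{lemma}\label{lemma:spread}
Let $j\ge0$ and $\ell\ge1$ be integers. Let $T$ be a random subset of a finite set $\Omega$, always of size at most $\ell$, with $\P(S\subset T)\le q^{|S|}$ whenever $|S|>j$. Suppose that $16q(\lfloor\log_2\ell\rfloor+1)\le p\le1$. Then, with probability at least $1-2^{-j-1}$, a $p$-random subset of $\Omega$ contains all but at most $j$ elements of some set in the support of $T$.
\end{lemma}

\subsection{Random matchings}
For $t\le N^{0.6}$, let $M_t=(e_1,\dots,e_t)$ be a uniformly random sequence of $t$ pairwise disjoint cells. By inclusion--exclusion, the number of cells disjoint from a given matching of size $t$ lies in the interval
\begin{equation}\label{eqn:free}
[\,N^2-3tN+2t^2,\ N^2-3tN+3t^2\,].
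\end{equation}
In particular, for every cell $f$,
\begin{equation}\label{eqn:cond}
\P(e_i=f\mid \text{the other entries of }M_t)\le 2/N^2.
\end{equation}

When $t$ is much larger than $\sqrt N$, independent cells are unlikely to form a matching. The next lemma shows that this does little harm if the structure we seek is itself a matching.

\begin{lemma}[From independent cells to matchings]\label{lemma:transfer}
Let $\CT$ be a family of matchings, and say that a set of cells \emph{fails} if it contains no member of $\CT$. Let $N^{-0.6}\le\theta\le1$. Suppose that, for every $u\ge0$, a sample of $u$ independent uniform cells fails with probability at most $Ke^{-2\theta u}$. Then for $\tau\le N^{0.6}$,
\[
\P(M_\tau\text{ fails})\le 8K\theta^{-2}e^{-\theta\tau/2}.
\]
\end{lemma}

\begin{proof}
Let $U$ consist of $u$ independent uniform cells, independent of $M_t$. Set $b(t,u)=\P(M_t\cup U\text{ fails})$ and $b(-1,u)=0$. Put $\eps=2\tau^2/N^2$ and $\gamma=12\tau/N$. We claim that for $0\le t<\tau$,
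\begin{equation}\label{eqn:rec}
b(t+1,u)\le(1+\eps)\Big[b(t,u+1)+\gamma\big(b(t-1,u)-b(t-1,u+1)\big)\Big].
\end{equation}

Let $M_t^+$ be $M_t$ followed by a uniform cell disjoint from it. By \eqref{eqn:free}, the law of $M_{t+1}$ is at most $1+\eps$ times the law of $M_t^+$. For the same reason, the law of $M_t-e_i$ is at most $1+\eps\le2$ times the law of $M_{t-1}$.

Generate $M_t^+$ by drawing a uniform cell $f$, and drawing again as necessary if it meets $M_t$. Suppose that $M_t^+\cup U$ fails but $M_t\cup\{f\}\cup U$ does not. Then $f$ meets some $e_i$. Also $M_t\cup U$ fails, so $f\ne e_i$, and a member of $\CT$ inside $M_t\cup\{f\}\cup U$ must use $f$. Being a matching, it avoids $e_i$. Thus $(M_t-e_i)\cup U$ fails, and ceases to fail when $f$ is added.

This last event has probability at most $2(b(t-1,u)-b(t-1,u+1))$, and it is determined by $M_t-e_i$, $f$ and $U$. Given these, $e_i$ meets $f$ with probability at most $6/N$, by \eqref{eqn:cond}. Summing over $i$ proves \eqref{eqn:rec}.

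Let $B_t=\sum_{u\ge0}e^{\theta u}b(t,u)$, so that $B_t\le B_0\le2K/\theta$. Multiplying \eqref{eqn:rec} by $e^{\theta u}$ and summing over $u$, we get
\[
B_{t+1}\le(1+\eps)\Big[e^{-\theta}B_t+\gamma\theta B_{t-1}-e^{-\theta}\big(b(t,0)-\gamma b(t-1,0)\big)\Big].
\]
Multiply this by $z^{t+1}$, where $z=e^{\theta/2}$, and sum over $0\le t<\tau$. Since $\gamma z\le1$, the terms involving $b$ have a nonpositive total. Hence $\Sigma=\sum_{t=0}^\tau z^tB_t$ satisfies
\[
\Sigma-B_0\le(1+\eps)\big(e^{-\theta/2}+\gamma\theta e^\theta\big)\Sigma\le(1-\theta/4)\Sigma.
\]
Here we used $e^{-\theta/2}\le1-\theta/3$, $\gamma=o(1)$ and $\eps=o(\theta)$. It follows that $z^\tau b(\tau,0)\le\Sigma\le8K/\theta^2$.
\end{proof}

\subsection{Cubic graphs}
For a set $U$ of nodes of a graph $\Gamma$, let $\partial_\Gamma U$ be the set of edges leaving $U$. We call $\Gamma$ a \emph{$\xi$-expander} if $|\partial_\Gamma U|\ge\xi|U|$ whenever $|U|\le v(\Gamma)/2$.

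Let $G_\nu$ be the random bipartite multigraph on $\nu$ black and $\nu$ white nodes formed by three independent uniform perfect matchings, coloured $1,2,3$. It is a random lift of the graph with two nodes and three parallel edges. We use two standard properties; see \cite{AL} for the first and \cite{GJR} for the Poisson law of short cycles, which gives the second.

\begin{fact}\label{fact:lift}
There is a constant $0<\xi<1$ such that $G_\nu$ is a $\xi$-expander with probability tending to $1$ as $\nu\to\infty$. For each fixed $g$, the probability that $G_\nu$ has girth at least $g$ tends to a positive limit.
\end{fact}

From now on we fix this $\xi$, put $\eta=\xi/2$, and fix an even integer $g\ge4/\xi+2$.

\begin{lemma}[Deleting distant nodes]\label{lemma:delete}
Let $G$ be a cubic $\xi$-expander of girth at least $g$, and let $F$ be a set of nodes at pairwise distance at least $g$. Then $\Gamma=G-F$ is an $\eta$-expander, and in particular is connected. A set of at most two edges disconnects $\Gamma$ only if it consists of the two edges of $\Gamma$ at a neighbour of $F$.
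\end{lemma}

\begin{proof}
Call the neighbours of $F$ \emph{ends}. Each end has degree two in $\Gamma$, and distinct ends are at distance at least $g-2$ in $\Gamma$. For both assertions it suffices to consider sets $U$ that are connected in $\Gamma$ and have $|U|\le v(\Gamma)/2$.

If $|U|\le g-2$, then $U$ induces a tree and contains at most one end. So $|\partial_\Gamma U|\ge|U|+1$, and $|\partial_\Gamma U|\le2$ only when $U$ is a single end.

If $|U|\ge g-1$, then each end in $U$ has at least $(g-2)/2$ nodes of $U$ within distance $(g-4)/2$ in $\Gamma$, and these sets are disjoint. So $U$ contains at most $2|U|/(g-2)\le\xi|U|/2$ ends. Therefore $|\partial_\Gamma U|\ge\eta|U|>2$.
\end{proof}

Now let $G$ be a cubic graph whose edges are properly coloured with $1,2,3$. A \emph{labelling} assigns a vertex of $V_i$ to each edge of colour $i$. The three labels at a node form its \emph{triple}. The node is \emph{satisfied} if its triple is a cell.

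\begin{lemma}[Exact count]\label{lemma:count}
Let $\Lambda$ be a connected subgraph of $G$, and let $w$ be a node of $\Lambda$. Fix arbitrary labels on all edges of $G$ outside $\Lambda$. Then exactly $N^{e(\Lambda)-v(\Lambda)+1}$ labellings of the edges of $\Lambda$ satisfy every node of $\Lambda$ other than $w$.
\end{lemma}

\begin{proof}
Take a spanning tree of $\Lambda$ rooted at $w$, and label the other edges of $\Lambda$ arbitrarily. Process the nodes other than $w$ from the leaves inwards. At each node two labels are known, and exactly one label on the edge to its parent completes them to a cell.
\end{proof}

The exempt node $w$ is what makes this count the same for all Latin squares. It will account for the one missing cell in our theorems.

\begin{remark}\label{rmk:small}
Two matchings of size $j$ on the same vertices, with connected union, give a labelled connected cubic graph on $2j$ nodes. By Lemma \ref{lemma:count} there are $O_j(N^{j+1})$ such pairs. For fixed $j$ and $p=N^{-1/2+o(1)}$, a $p$-random set therefore contains at most $N^{1-j/2+o(1)}$ of them on average.
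\end{remark}

\subsection{Almost perfect matchings}
We use the following case of a theorem of Molloy and Reed \cite[Theorem 2]{MR}; see also \cite[Section 2]{EGJ}.

\begin{theorem}[Molloy--Reed]\label{thm:MR}
Let $D$ be sufficiently large. If a $3$-uniform hypergraph has maximum degree at most $D$, and any two vertices lie in at most one hyperedge, then its hyperedges can be partitioned into at most $D+D^{3/4}$ matchings.
\end{theorem}

If in addition all degrees are at least $(1-\beta)D$, then the largest of these matchings misses at most a proportion $\beta+D^{-1/4}$ of the vertices.

\section{Spread trades: proof of Theorem \ref{thm:trade}}

Put $n=\lfloor\sqrt N/10\rfloor$, so that $n^2/N\le1/100$. Choose $c$ small enough that $k\le c\sqrt N$ implies $3^gk\le n/2$.

\subsection{The construction}
Take $G_{n+k}$ and call its last $k$ black nodes \emph{special}. Say that the graph is \emph{good} if it is a $\xi$-expander of girth at least $g$ and the special nodes are at pairwise distance at least $g$.

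By symmetry, we may first draw the graph and then pick the special nodes one at a time. Each is uniform among at least $n$ nodes, of which at most $3^gk\le n/2$ are too close to an earlier one. By Fact \ref{fact:lift}, there is an absolute constant $c_1>0$ such that
\begin{equation}\label{eqn:good}
\P(G_{n+k}\text{ is good})\ge c_12^{-k}.
\end{equation}

Let $G$ be $G_{n+k}$ conditioned on being good. Let the \emph{root} $w$ be the first white node at distance at least $g$ from all special nodes; it exists since $3^gk<n$. Let $\Gamma$ be $G$ with the special nodes deleted. By Lemma \ref{lemma:delete}, both $\Gamma$ and $\Gamma-w$ are $\eta$-expanders.

Label the $3k$ edges at the special nodes by the vertices of $L$: the edge of colour $i$ at the $j$-th special node receives the $j$-th vertex of $L\cap V_i$. Then choose the labels on the $3n$ edges of $\Gamma$ uniformly, subject to every node of $\Gamma-w$ being satisfied. Let $T$ be the set of triples at the $n$ black nodes of $\Gamma$. Lemma \ref{lemma:count}, applied to $\Gamma-Q$, gives the following.

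\begin{fact}\label{fact:indep}
Given $G$, if a set $Q$ of edges does not disconnect $\Gamma$, then its labels are independent and uniform.
\end{fact}

\subsection{Regular outcomes}
Put $r=\lceil\log N\rceil$. Let $\rho$ be the least integer with $(1+\eta/9)^\rho>2r/\eta$, and let
\[
\Delta=3^{\rho+3}r=(\log N)^{O(1)}.
\]
We call an outcome \emph{regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] All edges of $G$ have different labels.
\item[(R2)] Every vertex $v\notin L$ lies in at most $\Delta$ cells whose other two vertices are in $V(T)\cup L$ and are not both in $L$.
\end{itemize}
Under (R1), $T$ is a matching of size $n$ disjoint from $L$. Moreover, the triples at the white nodes other than $w$ form a matching of size $n+k-1$ inside $V(T)\cup L$. Thus (R1) implies part (i) of Theorem \ref{thm:trade}.

\begin{lemma}\label{lemma:regular}
The outcome is regular with probability at least $1/2$.
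\end{lemma}

\begin{proof}(of Lemma \ref{lemma:regular})
Fix $G$. By Lemma \ref{lemma:delete}, two edges of the same colour do not disconnect $\Gamma$. By Fact \ref{fact:indep}, (R1) therefore fails with probability at most $3(n^2/2+nk)/N\le1/10$. For (R2) we need larger sets of independent labels.

\begin{claim}\label{claim:far}
Let $Q_1,\dots,Q_r$ be sets of one or two edges, none of which disconnects $\Gamma$. Suppose that endpoints of edges in different $Q_i$ are at distance more than $\rho$ in $\Gamma$. Then $Q=\bigcup_iQ_i$ does not disconnect $\Gamma$.
\end{claim}

\begin{proof}
Otherwise, let $U$ be a smallest component of $\Gamma-Q$. Expansion gives $|U|\le2r/\eta$. As no single $Q_i$ disconnects $\Gamma$, the set $\partial_\Gamma U$ meets two of them, say $Q_1$ and $Q_2$. Let $U_h$ be the ball of radius $h$ in $\Gamma-Q$ around a node of $U$ incident with $Q_1$.

For $h\le\rho$, this ball is not incident with any $Q_i$ with $i\ne1$. In particular $U_h\ne U$. So at least $\max\{1,\eta|U_h|-2\}\ge\eta|U_h|/3$ edges of $\Gamma-Q$ leave $U_h$, and $|U_{h+1}|\ge(1+\eta/9)|U_h|$. This gives $|U|>2r/\eta$, a contradiction.
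\end{proof}

Suppose that (R1) holds and (R2) fails at $v$. To each cell counted in (R2), associate the set of one or two edges of $\Gamma$ whose labels are vertices of that cell other than $v$. These sets are pairwise disjoint, since two cells through $v$ have no other common vertex. None of them disconnects $\Gamma$. Indeed, by Lemma \ref{lemma:delete} it would otherwise be the pair of edges at a neighbour of a special node. That neighbour is satisfied, which would force $v\in L$.

Each of these sets is within distance $\rho$ of at most $3^{\rho+3}$ of them, itself included. Hence we can greedily select $r$ of them that satisfy the hypotheses of Claim \ref{claim:far}.

Now fix $v$ and such a selection of edge sets. Its labels are independent and uniform, by Fact \ref{fact:indep}. A pair of edges completes a cell with $v$ with probability $1/N$. A single edge completes a cell with $v$ and a vertex of $L$ with probability $k/N$. There are $n^2$ pairs and $2n$ single edges of the relevant colours. So the probability that (R1) holds and (R2) fails is at most
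\[
3N\Big(\frac{n^2+2nk}{N}\Big)^r\le3N(0.03)^r=o(1).\qedhere
\]
\end{proof}

\subsection{The spread estimate}

\begin{proof}(of Theorem \ref{thm:trade})
We use the law of $T$ conditioned on regularity. Only (ii) remains to be checked. Fix a set $S$ of $s\ge1$ cells, and put $q=n/N^2$ and $\kappa=\lceil1+3/\eta\rceil$. We bound the probability that the outcome is regular and $S\subset T$ in four steps.

\textit{Closure.} Consider such an outcome, and let $I$ be the set of black nodes of $\Gamma$ whose triples belong to $S$. Let $\Lambda$ be the component of $\Gamma-I$ with more than $v(\Gamma)/2$ nodes, or the empty graph if there is none. Only $3s$ edges meet $I$. By expansion, the other components have at most $3s/\eta$ nodes in total.

Let $\bar I\supset I$ and $J$ be the sets of black and white nodes of $\Gamma$ outside $\Lambda$. Then
\[
\sigma:=|\bar I|\le\kappa s,\qquad |J|\le\kappa s.
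\]
The edges of $\Gamma$ outside $\Lambda$ are exactly the $3\sigma$ edges at $\bar I$. Let $\bar S\supset S$ be the set of triples at $\bar I$, and let $M$ be the set of triples at $J$. The members of $M$ are disjoint subsets of $V(\bar S)\cup L$. The \emph{record} of the outcome consists of $\bar S$, the injection sending each cell of $\bar S$ to its black node, and $M$.

\textit{The probability of a record.} By (R1), a record specifies a black node and a colour for each vertex of $V(\bar S)\cup L$. Each triple of $M$ thus requires three specified coloured edges to have a common white endpoint. In $G_{n+k}$, these $|M|$ requirements hold with probability
\[
\big((n+k)(n+k-1)\cdots(n+k-|M|+1)\big)^{-2}\le(e/n)^{2|M|}.
\]
By \eqref{eqn:good}, passing to $G$ multiplies this bound by at most $2^k/c_1$.

Given $G$, the record determines $\Lambda$, which must be connected or empty. It also determines all labels outside $\Lambda$. By Lemma \ref{lemma:count}, at most $N^{e(\Lambda)-v(\Lambda)+1}$ of the $N^{e(\Gamma)-v(\Gamma)+1}$ allowed labellings agree with it. (If $\Lambda$ is nonempty and $w\notin\Lambda$, we discard the constraint at any one node of $\Lambda$.) The ratio of these two numbers is $N^{-3\sigma+\sigma+|M|}$. Since $e^2N/n^2\le1000$, a given record occurs with probability at most
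\begin{equation}\label{eqn:record}
c_1^{-1}2^k\,1000^{\kappa s}N^{-2\sigma}.
\end{equation}

\textit{Records with a given $\bar S$.} There are at most $n^\sigma$ injections. Apart from the triple at the root, each member of $M$ is a cell inside $V(\bar S)\cup L$ with at most one vertex in $L$. Since $\bar S$ comes from a regular outcome, each vertex of $V(\bar S)$ lies in at most $\Delta$ such cells. There are at most $1+\sigma^3\le8^\sigma$ possibilities for the triple at the root, counting its absence. Hence the number of records with a given $\bar S$ is at most
\begin{equation}\label{eqn:number}
n^\sigma\big(8(\Delta+1)^3\big)^{\kappa s}.
\end{equation}

\textit{Summing over $\bar S$.} We claim that
\begin{equation}\label{eqn:explore}
\sum_{\bar S}q^{|\bar S|-s}\le2^{3\kappa s},
\end{equation}
where $\bar S$ ranges over the sets that occur in a record.

For each such $\bar S$, fix one outcome giving it, and encode $\bar S$ as follows. Start with a list of the vertices of $V(S)$, in a fixed order, and process the list one vertex at a time. Suppose that the current vertex $v$ lies in a member $f$ of $M$, other than the triple at the root, and that $f$ meets a cell of $\bar S$ not yet listed. Then write down $f$ and the one or two new cells that it meets, and append the vertices of these cells to the list. Otherwise write a blank.

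Since $\Gamma-w$ is connected, each node of $\bar I\setminus I$ is joined to $I$ by a path avoiding $w$. A shortest such path stays in $\bar I\cup J$. So the procedure lists all of $\bar S$, in at most $3\kappa s$ steps. Pad the code with blanks to this length.

Give each new cell the weight $q$, and consider the options at one step, given the earlier steps. A blank has weight $1$. For two new cells there are $N$ choices of $f$ and at most $N$ choices of each cell, so the total weight is at most $N^3q^2=n^2/N$. If there is just one new cell, it shares exactly one vertex with $f$, and the remaining vertex of $f-v$ is listed or lies in $L$. This leaves at most $2(n+k)\le4n$ choices of $f$, so the total weight is at most $4nNq=4n^2/N$. The weights at each step therefore sum to at most $2$, which proves \eqref{eqn:explore}.

Combining \eqref{eqn:record}, \eqref{eqn:number}, \eqref{eqn:explore} and Lemma \ref{lemma:regular}, we obtain
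\[
\P(S\subset T\mid\text{regular})\le2c_1^{-1}2^k\big(64000(\Delta+1)^3\big)^{\kappa s}q^s.
\]
If $s>k/4$, then $2^k\le16^s$. As $\Delta=(\log N)^{O(1)}$ and $q\le N^{-3/2}$, part (ii) follows.
\end{proof}

\section{Absorbers in sparse random sets}

Put $k_0=\lfloor c\sqrt N\rfloor$, with $c$ as in Theorem \ref{thm:trade}.

\begin{definition}
A matching $P$ is a \emph{partial absorber} if
\[
\df(V(P)\cup L)\le3k/4
\]
for all $2\le k\le k_0$ and all $k$-balanced sets $L$ disjoint from $V(P)$.
\end{definition}

We fix the parameters
\[
p_*=16(\log N)^{C_0}N^{-3/2}(\lfloor\log_2N\rfloor+1),\qquad \lambda=2p_*N^2,\qquad \tau=\lceil200\lambda\log N\rceil.
\]
Both $\lambda$ and $\tau$ lie between $\sqrt N\log N$ and $\sqrt N(\log N)^{O(1)}$.

\begin{lemma}\label{lemma:absorber}
With probability $1-o(1)$, the random matching $M_\tau$ is a partial absorber.
\end{lemma}

\begin{proof}
Fix a $k$-balanced set $L$ with $2\le k\le k_0$, and put $j=\lfloor k/4\rfloor$. Let $\CT$ consist of all matchings obtained by deleting at most $j$ cells from a matching in the support given by Theorem \ref{thm:trade}. By Lemma \ref{lemma:spread}, a $p_*$-random set of cells fails to contain a member of $\CT$ with probability at most $2^{-j-1}$.

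Draw a Poisson number of independent uniform cells, with mean $\lambda$. Each cell then appears independently with probability $1-e^{-2p_*}\ge p_*$. So for every integer $h\ge0$, a Poisson sample of mean $h\lambda$ fails with probability at most $2^{-(j+1)h}$. Such a sample has at most $2h\lambda$ draws with probability at least $1/2$. By monotonicity, $u$ independent cells fail with probability at most
\[
2\cdot2^{-(j+1)\lfloor u/(2\lambda)\rfloor}\le2^{j+2}e^{-2\theta u},\qquad \theta=\frac{(j+1)\log2}{4\lambda}.
\]
We have $N^{-0.6}\le\theta\le1$ and $\theta\tau/2\ge17(j+1)\log N$. Lemma \ref{lemma:transfer} gives
\[
\P(M_\tau\text{ fails})\le2^{j+5}N^{1.2}N^{-17(j+1)}\le N^{-15(j+1)}.
\]
For each $k$ there are at most $N^{3k}\le N^{12(j+1)}$ sets $L$. So, with probability $1-o(1)$, the matching $P=M_\tau$ fails for no $L$.

Assume this, and let $L$ be disjoint from $V(P)$. Take $T$ in the support with $j':=|T\setminus P|\le j$, and take a matching of size $|T|+k-1$ inside $V(T)\cup L$. Delete its cells that meet $V(T\setminus P)$; there are at most $3j'$ of them. What remains lies inside $V(T\cap P)\cup L$, so we may add the cells of $P\setminus T$. The result is a matching inside $V(P)\cup L$ of size at least
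\[
(|T|+k-1-3j')+(\tau-|T|+j')=\tau+k-(2j'+1).
\]
Finally, $2\lfloor k/4\rfloor+1\le3k/4$ for all $k\ge2$.
\end{proof}

\begin{lemma}\label{lemma:embed}
There is an absolute constant $a\ge1$ such that the following holds with $p_1=(\log N)^a/\sqrt N$. With probability at least $1-N^{-3}$, a $p_1$-random set of vertices contains $V(P)$ for some partial absorber $P$ of size $\tau$.
\end{lemma}

\begin{proof}
Write $P=M_\tau$ and $d=\lceil15\tau^2/N\rceil$. We first show that, with probability $1-o(1)$, every vertex lies in at most $3d$ cells inside $V(P)$.

If this fails at $v$, then at least $3d$ of these cells are not entries of $P$. For each of them, the two vertices other than $v$ lie in two different entries of $P$. Each entry occurs in at most two of the resulting pairs, so some $d$ of the pairs are disjoint. By \eqref{eqn:cond}, the probability that this happens for some $v$ is at most
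\[
3N\,\frac{\tau^{2d}}{d!}\Big(\frac2N\Big)^d\le3Ne^{-d}=o(1).
\]
Let $\mathcal E$ be the event that this degree bound holds and $P$ is a partial absorber. By Lemma \ref{lemma:absorber}, $\P(\mathcal E)\ge1/2$.

Let $S$ be a nonempty set of vertices for which $\mathcal E$ and $S\subset V(P)$ can occur together. Then $|S|\le3\tau$, and each vertex lies in at most $3d$ cells inside $S$. If $S\subset V(P)$, the entries of $P$ partition $S$ into singletons, pairs and cells. Put $x=2\tau/N$. By \eqref{eqn:cond}, a given partition with $s_2$ pairs and $s_3$ cells occurs with probability at most
\[
x^{|S|}\Big(\frac1{2\tau}\Big)^{s_2}\Big(\frac N{4\tau^2}\Big)^{s_3}.
\]
We sum over partitions by repeatedly choosing the block of the first unassigned vertex. This gives
\[
\P(S\subset V(P))\le x^{|S|}\Big(1+\frac{3\tau}{2\tau}+\frac{3dN}{4\tau^2}\Big)^{|S|}\le(15x)^{|S|}.
\]
Hence $\P(S\subset V(P)\mid\mathcal E)\le(60\tau/N)^{|S|}$ for every nonempty $S$.

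By Lemma \ref{lemma:spread} with $j=0$, a random set of density $O(\tau\log N/N)$ contains the vertices of a partial absorber of size $\tau$ with probability at least $1/2$. Take the union of $\lceil3\log_2N\rceil$ independent such sets.
\end{proof}

\begin{lemma}[Repeated absorption]\label{lemma:iterate}
Let $W$ be balanced, and let $M$ be a matching inside $W$ that misses $\ell$ vertices of each part of $W$. If $M$ contains at least $4\ell/k_0+2\log N$ pairwise disjoint partial absorbers, then $\df(W)\le1$.
\end{lemma}

\begin{proof}
Suppose that the current matching misses $\ell'\ge2$ vertices of each part. Choose a $k$-balanced set $L$ of missed vertices, where $k=\min\{\ell',k_0\}$. Replace an unused partial absorber $P$ by a largest matching inside $V(P)\cup L$. This reduces $\ell'$ by at least $k/4$ and leaves the other partial absorbers intact. There are at most $4\ell/k_0$ steps with $\ell'>k_0$, and at most $2\log N$ further steps.
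\end{proof}

\section{The threshold: proof of Theorems \ref{thm:main} and \ref{thm:robust}}\label{sect:main}

We deal with the lower bound first.

\begin{proof}(of Proposition \ref{prop:lower})
Write $W_m=X\cup Y\cup Z$ and fix the set $X$ of rows. For $x\in X$, let $S_x$ be the set of the $m$ symbols in row $x$ and the columns of $Y$. Call $x$ \emph{isolated} if $S_x\cap Z=\emptyset$. Two isolated rows force $\df(W_m)\ge2$.

As $m^3=o(N^2)$, the set $Z$ avoids a given set of $s\le2m$ symbols with probability $(1+o(1))e^{-sm/N}$. So the expected number of isolated rows is $(1+o(1))me^{-m^2/N}$, which tends to infinity.

For $x\ne x'$, put $\omega=|S_x\cap S_{x'}|$. A symbol occupies different columns in the two rows, so $\E\omega\le m^2/N$. Since $0\le\omega\le m$, convexity gives
\[
\E e^{\omega m/N}\le1+\frac{\E\omega}m\,e^{m^2/N}\le1+\frac mN\,N^{(1-\eps)^2/2}=1+o(1).
\]
Thus both rows are isolated with probability at most $(1+o(1))e^{-2m^2/N}$. Chebyshev's inequality completes the proof.
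\end{proof}

\begin{proof}(of Theorem \ref{thm:robust})
With $a$ and $p_1$ as in Lemma \ref{lemma:embed}, put
\[
C=4a+4,\qquad\delta=(\log N)^{-a-1},\qquad D=p^2N,\qquad h=\lfloor\delta p/p_1\rfloor.
\]
Then $D\ge\delta^{-8}$, and
\begin{equation}\label{eqn:h}
h=(1+o(1))\,\delta^2p\sqrt N\log N\ge\log^2N.
\end{equation}
All uses of Chernoff's inequality below have failure probability $O(N^{-2})$, including the union bounds over vertices.

\textit{Reserving the absorbers.} Give the vertices independent uniform marks in $[0,1]$. Let $R$ and $R_0$ consist of the vertices with marks at most $p$ and at most $\delta p$, respectively. For $1\le i\le h$, the vertices with marks in $((i-1)p_1,ip_1]$ form a $p_1$-random set. By Lemma \ref{lemma:embed}, with probability $1-O(N^{-2})$ each of these sets contains a partial absorber $P_i$ of size $\tau$. Choose $P_i$ as a function of that set, and let $A=\bigcup_iV(P_i)\subset R_0$.

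The \emph{link} of a vertex $v$ is the set of the $N$ pairs that form a cell with $v$. These pairs partition the two parts not containing $v$. By Chernoff's inequality, we may assume that
\begin{equation}\label{eqn:R0}
\big||R_0\cap V_i|-\delta pN\big|\le\delta^2pN\qquad(i=1,2,3),
\end{equation}
and that every link has at most $2\delta^2D$ pairs inside $R_0$. Condition on $R_0$ and the marks of its vertices. Each other vertex now belongs to $R$ independently with probability
\[
p'=\frac{p-\delta p}{1-\delta p}=(1+O(\delta))p.
\]

\textit{Covering most of the rest.} Write the conditional probability that $u\in R\setminus A$ as $p'+\phi(u)$. Then $|\phi|\le1$, and $\phi$ vanishes outside $R_0$. By \eqref{eqn:R0},
\[
\sum_{u\in V_i}\phi(u)=(1-p')|R_0\cap V_i|-h\tau=\Phi+O(\delta^2pN),
\]
where $\Phi=(1-p')\delta pN-h\tau=O(\delta pN)$ does not depend on $i$.

The number of pairs in the link of $v$ that lie inside $R\setminus A$ is a sum of independent indicators. Its mean is
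\[
\sum_{\{u,u'\}}(p'+\phi(u))(p'+\phi(u'))=D'+O(\delta^2D),
\]
where $D'=(p')^2N+2p'\Phi=(1+O(\delta))D$ does not depend on $v$. Since $\delta^4D\ge\log^2N$, Chernoff's inequality lets us assume that all these numbers are $D'+O(\delta^2D)$, and that $|R|=O(pN)$.

As $D^{-1/4}\le\delta^2$, Theorem \ref{thm:MR} gives a matching inside $R\setminus A$ that misses $O(\delta^2pN)$ of its vertices. Adding $P_1,\dots,P_h$, we obtain a matching $M$ inside $R$ that misses $O(\delta^2pN)$ vertices of $R$.

\textit{Absorption.} Let $W$ be any balanced set satisfying \eqref{eqn:perturb}. Delete from $M$ the cells that meet $R\setminus W$. The remaining matching lies inside $W$ and misses $\ell=O(\delta^2pN)$ vertices of each part of $W$. By \eqref{eqn:perturb} and \eqref{eqn:h}, it still contains at least $h/2$ of the $P_i$. Also by \eqref{eqn:h},
\[
4\ell/k_0+2\log N=O(\delta^2p\sqrt N+\log N)=o(h).
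\]
Lemma \ref{lemma:iterate} now gives $\df(W)\le1$.
\end{proof}

\begin{proof}(of Theorem \ref{thm:main})
Let $C$ be the constant of Theorem \ref{thm:robust}. We prove the statement with $C+1$. Put
\[
p=\big(1-(\log N)^{-C-1}\big)m/N.
\]
Using independent uniform marks, let $W_m$ consist of the $m$ vertices with the smallest marks in each part, and let $R$ consist of the vertices with marks at most $p$. By Chernoff's inequality, with probability $1-O(N^{-2})$ we have $R\subset W_m$ and $|W_m\setminus R|\le6m(\log N)^{-C-1}$. Then $W_m$ satisfies \eqref{eqn:perturb}, and Theorem \ref{thm:robust} applies.
\end{proof}

\begin{proof}(of Corollary \ref{cor:absorbing})
Using marks as above, take $\lceil\log^2N\rceil$ disjoint $p_1$-random sets. By Lemma \ref{lemma:embed}, with positive probability each contains a partial absorber of size $\tau$. Their union is absorbing by Lemma \ref{lemma:iterate}.

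Conversely, let $A$ be a matching with $(|A|+2)^2\le N-2$. Choose two rows and two columns outside $V(A)$. Together with the rows and columns of $A$, they span a subarray that omits at least two symbols. Let $L$ consist of these two rows, two columns and two symbols. Then $\df(V(A)\cup L)\ge2$. So an absorbing matching has $(|A|+2)^2\ge N-1$, and hence $|A|\ge\sqrt N-3$.
\end{proof}

\section{Further comments}

We have not tried to optimize $C$. Logarithmic factors are lost in (R2), in both uses of Lemma \ref{lemma:spread}, and in the union bounds. The argument as written does not reach the order $\sqrt{N\log N}$.

\subsection{Further problems}
We end with three questions that our proof leaves open.

\begin{itemize}
\item Is $\sqrt{(N\log N)/2}$ the sharp threshold in Problem \ref{problem} for every Latin square?

\vskip2mm

\item Can the first bound in \eqref{eqn:perturb} be raised to $p^2N/(\log N)^{O(1)}$? Deleting $O(p^2N)$ vertices is enough to isolate two rows.

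\vskip2mm

\item Does Theorem \ref{thm:main} remain true if the $m$ symbols are fixed in advance, and only the rows and columns are random?
\end{itemize}

\appendix

\section{Proof of Lemma \ref{lemma:spread}}\label{app}

We use the minimal fragments of \cite{PP}. Put $r=\lfloor\log_2\ell\rfloor+1$ and $\ell_i=\ell/2^i$. Let $W_1,\dots,W_r$ be independent $16q$-random subsets of $\Omega$. It suffices to prove the conclusion for their union $W$.

Let $\CT_0$ be the support of $T$. Suppose that a family $\CT_{i-1}$ of sets of size at most $\ell_{i-1}$ has been defined from $W_1,\dots,W_{i-1}$. For $F\in\CT_{i-1}$, let $F^*$ be a smallest set of the form $F'\setminus W_i$ with $F'\in\CT_{i-1}$ and $F'\subset F\cup W_i$, breaking ties by a fixed rule. Note that $F^*\subset F$. Put $F^*$ into $\CU_i$ if $|F^*|>\ell_i$, and into $\CT_i$ otherwise.

Condition on $\CT_{i-1}$, and fix $s$ with $\ell_i<s\le\ell_{i-1}$. For each $Z\subset\Omega$ that contains a member of $\CT_{i-1}$, fix one such member $\chi(Z)$. If $U\in\CU_i$ has size $s$, then $Z=W_i\cup U$ contains a member of $\CT_{i-1}$, and $\chi(Z)\setminus W_i\subset U$. Minimality forces equality, so $U\subset\chi(Z)$. Thus a given $Z$ arises from at most $2^{\ell_{i-1}}\le4^s$ pairs $(W_i,U)$. Since
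\[
\P(W_i=Z\setminus U)\le(16q)^{-s}\,\P(W_i=Z),
\]
the expected number of sets of size $s$ in $\CU_i$ is at most $(4q)^{-s}$. Each size $s$ belongs to only one round, so
\begin{equation}\label{eqn:cost}
\E\sum_{i=1}^r\ \sum_{U\in\CU_i,\ |U|>j}q^{|U|}\le\sum_{s>j}4^{-s}\le2^{-j-1}.
\end{equation}

Suppose that $|F\setminus W|>j$ for all $F\in\CT_0$. By induction, each member of $\CT_i\cup\CU_i$ contains $F\setminus W$ for some $F\in\CT_0$, and so has more than $j$ elements. As $\ell_r<1$, the family $\CT_r$ is empty. Therefore every member of $\CT_0$ contains a member of some $\CU_i$. By the hypothesis on $T$, the double sum in \eqref{eqn:cost} is then at least $1$. Markov's inequality finishes the proof. \qed

\end{document}
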